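\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\EE}{\mathsf{E}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Tails of translation-invariant entire functions and of stationary solutions to elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study random solutions with a translation-invariant law to a homogeneous elliptic equation with constant coefficients in $\R^d$, $d\ge2$. Entire and harmonic functions are the main examples. We prove that a nonincreasing function $T(t)\ge e^{-t}$ majorizes the tail of $\log\log|u(0)|$ for some nonconstant solution $u$ if and only if $\int^\infty(T(t)/t)^{1/d}dt=\infty$. For entire functions this closes the gap between the tail estimates of Buhovsky, Gl\"ucksam, Logunov and Sodin. In particular, the mean of $\log^+\log^+|u(0)|$ can be finite. We also find the slowest growth compatible with a given regular tail.
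\end{abstract}

\section{Introduction and main results}

Two questions are studied below:

\noindent 1) how light the tail of a nonconstant stationary solution can be,

\noindent 2) how slowly a stationary solution with a given tail can grow,

\noindent for the equation
\begin{equation}\label{eq}
Lu:=\sum_{|\alpha|=m}c_\alpha\partial^\alpha u=0\quad\text{in }\R^d,\quad d\ge2,\ m\ge1,
\end{equation}
whose constant complex coefficients satisfy the ellipticity condition
\begin{equation}\label{ell}
\sum_{|\alpha|=m}c_\alpha\xi^\alpha\ne0\quad\forall\,\xi\in\R^d\setminus\{0\}.
\end{equation}
The choice $d=2$, $L=\bar\partial$ gives entire functions, and $L=\Delta$ gives harmonic functions. Let $\mathcal H$ be the space of all solutions of \eqref{eq} with locally uniform convergence. A \emph{stationary solution} is a random element $u$ of $\mathcal H$ whose law is invariant under translations. We call it \emph{nontrivial} if it is nonconstant with positive probability. Put $\ell(s):=\log\log\max(s,e)$, and measure the tail and the growth of $u$ by
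\begin{equation}\label{Tg}
T_u(t):=\PP\{\ell(|u(0)|)>t\},\qquad g_u(R):=\ell\Big(\max_{|x|\le R}|u(x)|\Big).
\end{equation}

Nontrivial stationary entire functions were discovered by B.~Weiss \cite{We} in response to a question of G.~Mackey. He constructed them over every free action of the plane. Here a \emph{free action} is a Borel action $\tau$ of $\R^d$ with trivial stabilizers on a standard Borel space $\Omega$, preserving a probability measure $\PP$. A solution \emph{over} this action is a Borel map $\omega\mapsto u_\omega\in\mathcal H$ with $u_{\tau_y\omega}=u_\omega(\cdot+y)$. Weiss's theorem was extended to several complex variables in \cite{GW}. Qualitative equivariant constructions for other equations, including the Poisson equation in $\R^d$, were developed in \cite{SSW}. On the lattice the phenomenon disappears: stationary harmonic functions on $\mathbb Z^d$ are constant \cite{BR}.

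The quantitative theory began with the work of L.~Buhovsky, A.~Gl\"ucksam, A.~Logunov and M.~Sodin \cite{BGLS}. They showed that the least possible growth $g_u(R)$ of a stationary entire function lies between $\log^{2-\varepsilon}R$ and $\log^{2+\varepsilon}R$; growth bounds over arbitrary free actions were obtained in \cite{Gl}. As for the tails, by \cite[Theorem~3]{BGLS} every nontrivial stationary entire function satisfies
\begin{equation}\label{oldA}
\EE\,\ell(|u(0)|)^{1+\varepsilon}=\infty\quad\forall\,\varepsilon>0,
\end{equation}
and there is one for which
\begin{equation}\label{oldB}
T_u(t)\le Ct^{-1}\quad\forall\,t\ge1.
\end{equation}
These results do not decide whether the first moment of $\ell(|u(0)|)$ can be finite, or whether any tail lighter than \eqref{oldB} occurs. For $d\ge3$, harmonic examples can be obtained from planar ones by adding dummy variables, but we know of no earlier result on the optimal tail.

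We show that for every equation \eqref{eq} the answer is given by a Dini-type integral. For a nonincreasing function $T:[0,\infty)\to[0,1]$ put
\begin{equation}\label{S}
S_T(t):=\int_0^t\Big(\frac{T(s)}s\Big)^{1/d}ds.
\end{equation}

\begin{theorem}\label{Th1}
Let a nonincreasing function $T:[0,\infty)\to(0,1]$ satisfy the technical condition
\begin{equation}\label{tech}
T(t)\ge e^{-t}\quad\text{for all large }t
\end{equation}
and the condition
\begin{equation}\label{div}
\int_1^\infty\Big(\frac{T(t)}t\Big)^{1/d}dt=\infty.
\end{equation}
Then over every free action there exists an almost surely nonconstant solution $u$ of \eqref{eq} with $T_u(t)\le T(t)$ for all $t\ge0$. If, in addition,
\begin{equation}\label{reg}
\limsup_{t\to\infty}T(2t)/T(t)<1,
\end{equation}
then $u$ can be chosen so that also
\begin{equation}\label{upper}
\limsup_{R\to\infty}\frac{S_T(g_u(R))}{\log R}<\infty\quad\text{almost surely}.
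\end{equation}
\end{theorem}

Our second result says that neither \eqref{div} nor \eqref{upper} can be improved. It requires no regularity of $T$.

\begin{theorem}\label{Th2}
Let $u$ be a nontrivial stationary solution of \eqref{eq}, and let $T_u\le T\le1$, where $T$ is nonincreasing. Then \eqref{div} holds, and
\begin{equation}\label{lower}
\limsup_{R\to\infty}\frac{S_T(g_u(R))}{\log R}>0
\end{equation}
almost surely on the event that $u$ is nonconstant.
\end{theorem}

The criterion has the following form in terms of moments.

\begin{corollary}\label{Cor}
Let $\Phi:[0,\infty)\to(0,\infty)$ be nondecreasing, with $\int_0^\infty\Phi(t)e^{-t}dt<\infty$. A nontrivial stationary solution with $\EE\,\Phi(\ell(|u(0)|))<\infty$ exists if and only if
\begin{equation}\label{mom}
\int_1^\infty\Phi(t)^{-\frac1{d-1}}dt=\infty.
\end{equation}
\end{corollary}

\begin{remark}
A tail $T_u(t)=O(t^{1-d}\log^{-a}t)$ is possible for a nontrivial solution exactly when $a\le d$. The moment $\EE\,\ell(|u(0)|)^p$ can be finite exactly when $p\le d-1$. Thus for entire functions \eqref{oldA} fails at $\varepsilon=0$, and \eqref{oldB} improves to $t^{-1}\log^{-2}t$ but not to $t^{-1}\log^{-2-\varepsilon}t$.
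\end{remark}

\begin{remark}
A lighter tail forces faster growth. Let $T(t)=\min(1,t^{-\gamma})$. If $0<\gamma<d-1$, there is a nonconstant solution with $T_u\le T$ and
\[
g_u(R)=O\big((\log R)^{\frac d{d-1-\gamma}}\big),
\]
and $O$ cannot be replaced by $o$. If $\gamma=d-1$, the same is true of the bound $\log g_u(R)=O(\log R)$. In particular, no nontrivial stationary entire function has both the tail \eqref{oldB} and the nearly minimal growth found in \cite{BGLS}.
\end{remark}

\begin{remark}
Replacing $T$ by $\max(T(t),e^{-t})$ does not affect \eqref{div}. So, without \eqref{tech}, Theorem~\ref{Th1} still gives a solution with $T_u(t)\le\max(T(t),e^{-t})$. The law of $u$ is ergodic whenever the action is. If the coefficients of $L$ are real, our construction gives a real $u$.
\end{remark}

Convergence of the integral in \eqref{div} is, after rearrangement, the condition of Y.~Domar \cite{Do2} for local boundedness of subharmonic functions lying below a given majorant; see also \cite{Ra}. Theorem~\ref{Th2} is a stationary counterpart of that result. The main new point is Theorem~\ref{Th1}. Its proof uses Runge's classical shifting of poles. We move the poles to infinity along the edges of a stationary forest (compare Tsirelson's stationary vector fields with positive divergence \cite{Ts}), through chains of balls whose radii are dictated by $T$.

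The remaining text has three parts. Section~2 contains the construction, stated as the auxiliary Theorem~\ref{Th3}. In Section~3 we choose the radii and obtain Theorem~\ref{Th1}. Theorem~\ref{Th2} is proved in Section~4. Sections 3 and 4 each end with one half of Corollary~\ref{Cor}.

\section{Shifting of poles along stationary chains of balls}

We write $B(x,r)$ for a closed ball, $B_r:=B(0,r)$, $|A|$ for Lebesgue measure and $\|\mu\|$ for total variation. In this section and in Section~4 the constants $c,C,C_i$ depend only on $L$, and $C_i\ge1$.

Two classical facts about $L$ will be used; see \cite[\S4.4 and Theorem~7.1.20]{Ho} and \cite[Chapter~III]{Jo}. First, a solution $u$ in a neighbourhood of $B(x,r)$ satisfies
\begin{equation}\label{cauchy}
|\partial^\alpha u(x)|\le C_0^{|\alpha|}\alpha!\,r^{-|\alpha|}\max_{B(x,r)}|u|\quad\forall\,\alpha.
\end{equation}
In particular, locally uniform limits of solutions are solutions, and bounded solutions in $\R^d$ are constant. Second, $L$ has a fundamental solution $E$, smooth in $\R^d\setminus\{0\}$, whose derivatives of order $m+1$ are homogeneous of degree $-d-1$ there. We take $E$ real if $L$ is real.

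Fix a free action $(\Omega,\tau,\PP)$. For every $r>0$ it has a Borel cross-section which is a maximal $r$-separated subset of each orbit; see \cite{Ke} and \cite[\S2]{Sl}. Taking $r=2^k$ and recording the vectors $x$ for which $\tau_x\omega$ belongs to the cross-section, we get measurable random sets $X_k=X_k(\omega)\subset\R^d$, $k=0,1,\dots$, such that
\begin{equation}\label{nets}
\begin{split}
&X_k(\tau_y\omega)=X_k(\omega)-y,\qquad |x-x'|\ge2^k\ \text{ for distinct }x,x'\in X_k,\\
&X_k\cap B(y,d\,2^k)\ne\emptyset\quad\forall\,y\in\R^d.
\end{split}
\end{equation}
Nothing else about the action is needed. If one only wants an invariant law, one may take $X_k=2^k\mathbb Z^d+\xi_k$, with $\xi_k$ independent and uniform in $[0,2^k]^d$.

\begin{theorem}\label{Th3}
Let numbers $\rho_j$, $j\ge1$, satisfy
\begin{equation}\label{rho}
0<\rho_j\le1,\qquad\rho_{j+1}\ge\frac{\rho_j}9,\qquad\sum_j\rho_j=\infty,\qquad\sum_j\rho_j^d<\infty.
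\end{equation}
Then there exists an almost surely nonconstant solution $u$ over $(\Omega,\tau,\PP)$ such that
\begin{equation}\label{auxtail}
T_u(J)\le C_*\sum_{j\ge J}\rho_j^d\quad\text{for all large integers }J,
\end{equation}
and, almost surely,
\begin{equation}\label{auxgrowth}
\sum_{j\le g_u(R)}\rho_j\le C_*\log R\quad\text{for all large }R.
\end{equation}
The constant $C_*\ge1$ depends only on $L$.
\end{theorem}

\begin{proof}
All measures on $\R^d$ in this proof are finitely supported. We say that a measure has \emph{order} $n$ if it annihilates all polynomials of degree less than $n$.

\begin{lemma}\label{Lpot}
Let a measure $\nu$ of order $n\ge m+1$ be supported in $B(a,s)$. Then
\begin{equation}\label{pot}
|E*\nu(y)|\le\|\nu\|\Big(\frac{C_1s}{|y-a|}\Big)^n|y-a|^{m-d}\quad\text{if }|y-a|\ge2s.
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{cauchy} in $B(x,|x|/2)$ to the derivatives of $E$ of order $m+1$. This gives $|\partial^\alpha E(x)|\le C^n\alpha!\,|x|^{m-d-n}$ for $|\alpha|=n$. There are at most $d^n$ such multi-indices. Hence on $B(a,s)$ the function $z\mapsto E(y-z)$ differs from its Taylor polynomial of degree $n-1$ at $a$ by at most $(Cds)^n(|y-a|/2)^{m-d-n}$. Integrating against $\nu$, we get \eqref{pot}.
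\end{proof}

\begin{lemma}\label{Lshift}
Let $n\ge1$, $|a'-a|\le r$, and let $\mu$ be supported in $B(a,r)$. There is a measure $\tilde\mu$ supported in $B(a',r/9)$ such that $\tilde\mu-\mu$ has order $n$ and $\|\tilde\mu\|\le C_2^n\|\mu\|$. It is given by a Borel formula which commutes with translations.
\end{lemma}

\begin{proof}
The Lagrange basis polynomials $l_0,\dots,l_n$ for the nodes $0,\frac1n,\dots,1$ satisfy
\[
\sum_{i=0}^n|l_i(s)|\le\sum_{i=0}^n\frac{n^n(|s|+1)^n}{i!\,(n-i)!}\le\big(2e(|s|+1)\big)^n.
\]
Put $h=r/(9\sqrt d)$ and
\[
\tilde\mu:=\sum_{i\in\{0,\dots,n\}^d}\delta_{a'+hi/n}\int\prod_{q=1}^dl_{i_q}\Big(\frac{y_q-a_q'}h\Big)d\mu(y).
\]
All nodes lie in $B(a',r/9)$. Interpolation reproduces polynomials of degree at most $n$, so $\tilde\mu-\mu$ has order $n$. Since $|y_q-a'_q|/h\le18\sqrt d$ on $B(a,r)$, the norm estimate holds with $C_2=(2e(18\sqrt d+1))^d$.
\end{proof}

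We now define the chains. Let $j_0$ be a large integer. Finitely many lower bounds will be imposed on it, each depending only on $L$ and $\{\rho_j\}$. Since $\sum\rho_j=\infty$ and $\rho_j\le1$, the integers $j\ge j_0$ can be split into consecutive blocks $I_k=\{j_k\le j<j_{k+1}\}$, $k\ge0$, with
\begin{equation}\label{blocks}
2d\le\Sigma_k:=\sum_{j\in I_k}\rho_j\le2d+1.
\end{equation}
For $j\in I_k$ put $r_j:=2^k\rho_j$. Then $k\le j$, and by \eqref{rho}
\begin{equation}\label{r}
r_{j+1}\ge r_j/9,\qquad\rho_19^{-j}\le r_j\le2^k\le2^j.
\end{equation}
For $x\in X_k$ let $\pi_k(x)$ be the nearest point of $X_{k+1}$, with ties broken lexicographically. By \eqref{nets}, $|\pi_k(x)-x|\le d\,2^{k+1}$, and each point has at most $N=N(d)$ preimages under $\pi_k$. Divide the segment from $x$ to $\pi_k(x)$ into consecutive segments $[a_j(x),a_j'(x)]$, $j\in I_k$, with lengths proportional to $\rho_j$. (If $\pi_k(x)=x$, all of them reduce to $x$.) By \eqref{blocks},
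\begin{equation}\label{step}
|a_j'(x)-a_j(x)|\le d\,2^{k+1}\rho_j/\Sigma_k\le r_j.
\end{equation}

Next we define measures $\mu_j^x$, $j\in I_k$, $x\in X_k$, of order $m+1$ and supported in $B(a_j(x),r_j)$. We start from the finite differences
\begin{equation}\label{start}
\mu_{j_0}^x:=h^{-m-1}\sum_{i=0}^{m+1}(-1)^i\binom{m+1}i\delta_{x+ihe_1},\qquad h:=\frac{r_{j_0}}{m+1},\quad x\in X_0.
\end{equation}
Given $\mu_j^x$, let $\tilde\mu_j^x$ be the measure from Lemma~\ref{Lshift} with $n=2^j$, $a=a_j(x)$, $a'=a_j'(x)$, $r=r_j$. If $j+1\in I_k$, set $\mu_{j+1}^x:=\tilde\mu_j^x$. If $j+1=j_{k+1}$, the chains merge, and we set
\[
\mu_{j+1}^{x'}:=\sum_{x\in X_k:\ \pi_k(x)=x'}\tilde\mu_j^x,\qquad x'\in X_{k+1}.
\]
The condition on the supports is preserved by \eqref{r}. We require $2^{j_0}\ge2(m+1)$, so the order $m+1$ is preserved too.

Put $b:=\log(NC_2)$. By \eqref{r}, $\|\mu_{j_0}^x\|=(2/h)^{m+1}\le\exp(b2^{j_0})$ for large $j_0$. Step $j$ multiplies the supremum of the norms by at most $NC_2^{2^j}\le\exp(b2^j)$. Therefore
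\begin{equation}\label{norm}
\|\mu_j^x\|\le\exp(b2^j),\qquad\|\tilde\mu_j^x\|\le\exp(b2^{j+1}).
\end{equation}
For $j\in I_k$ introduce the potentials and the exceptional sets
\begin{equation}\label{uG}
u_j:=\sum_{x\in X_k}E*\mu_j^x,\qquad G_j:=\bigcup_{x\in X_k}B(a_j(x),\Lambda r_j),\qquad\Lambda:=(2C_1e^{2b+2})^2.
\end{equation}
By \eqref{pot}, on a fixed compact set the distant terms of the series are $O(|x|^{-d-1})$. So the series converges absolutely and locally uniformly off the supports of the measures, and $Lu_j=0$ there.

\begin{lemma}\label{Lest}
If $j_0$ is large, then for all $j\ge j_0$ and $y\notin G_j$
\begin{equation}\label{est}
|u_j(y)|\le\exp\big((b+2)2^j\big),\qquad|u_{j+1}(y)-u_j(y)|\le\exp(-2^j).
\end{equation}
\end{lemma}

\begin{proof}
Let $j\in I_k$, $n=2^j$ and $t_x:=r_j/|y-a_j(x)|\le\Lambda^{-1}$. The set $X_k$ is $2^k$-separated, $|a_j(x)-x|\le d\,2^{k+1}$, and $r_j\le2^k$. Hence for $s\ge r_j$ at most $C(s/r_j)^d$ points $x\in X_k$ satisfy $|y-a_j(x)|\le s$. Summing over dyadic values of $s$, we obtain
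\begin{equation}\label{sum}
\sum_{x\in X_k}t_x^{d+1}\le C.
\end{equation}
The measure $\mu_j^x$ has order $m+1$ and is supported in $B(a_j(x),r_j)$. The measure $\tilde\mu_j^x-\mu_j^x$ has order $n$ and is supported in $B(a_j(x),2r_j)$. Since $\Lambda\ge4$, Lemma~\ref{Lpot} and \eqref{norm} give
\begin{align*}
|E*\mu_j^x(y)|&\le e^{bn}C_1^{m+1}r_j^{m-d}\,t_x^{d+1},\\
|E*(\tilde\mu_j^x-\mu_j^x)(y)|&\le2e^{2bn}(2C_1)^nr_j^{m-d}\,t_x^{n-m-1}\,t_x^{d+1}.
\end{align*}
Here $t_x^{n-m-1}\le\Lambda^{-n/2}$. By \eqref{r}, any fixed multiple of $r_j^{m-d}$ is at most $e^n$ once $j_0$ is large. We sum over $x$, using \eqref{sum} and the identity $u_{j+1}=\sum_{x\in X_k}E*\tilde\mu_j^x$. This yields $|u_j(y)|\le e^{(b+1)n}$ and
\[
|u_{j+1}(y)-u_j(y)|\le\big(2C_1e^{2b+1}\Lambda^{-1/2}\big)^n=e^{-n}.\qedhere
\]
\end{proof}

To pass to the limit, we need the sets $G_j$ to leave every bounded region.

\begin{lemma}\label{Lprob}
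We have $\PP\{0\in G_j\}\le C_3\rho_j^d$. Moreover, almost surely, for all large $k$
\begin{equation}\label{free}
B_{2^{k/2}}\cap G_j=\emptyset\quad\forall\,j\ge j_k.
\end{equation}
\end{lemma}

\begin{proof}
For a stationary random set $V$, Fubini's theorem gives
\begin{equation}\label{fub}
\PP\{0\in V\}=\EE\,|V\cap B_r|/|B_r|\quad\forall\,r>0.
\end{equation}
Suppose that $V=\bigcup_{x\in X_k}V_x$, where $V_x\subset B(x,C2^k)$ and $|V_x|\le v$. Only boundedly many $V_x$ meet $B_{2^k}$, so $\PP\{0\in V\}\le C2^{-kd}v$.

We apply this to two sets. The first is $G_j'$, defined as $G_j$ with the radii doubled. The second is $H_k$, the closed $2^{1+k/2}$-neighbourhood of the union of the segments $[x,\pi_k(x)]$, $x\in X_k$. We get
\[
\PP\{0\in G_j'\}\le C_3\rho_j^d,\qquad\PP\{0\in H_k\}\le C2^{-k(d-1)/2}.
\]
Both bounds are summable. Hence almost surely the origin belongs to only finitely many of the sets $G'_j$, $H_k$.

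If $j\in I_k$ and $B(a_j(x),\Lambda r_j)$ meets $B_{2^{k/2}}$, then $|a_j(x)|\le2\max(\Lambda r_j,2^{k/2})$, and so $0\in G_j'\cup H_k$. Thus for all large $k$ the ball $B_{2^{k/2}}$ misses every $G_j$ with $j\in I_k$. These balls increase with $k$, and \eqref{free} follows.
\end{proof}

Let $\Omega_0$ be the set of those $\omega$ for which every ball meets only finitely many $G_j$. This is an invariant Borel set, and $\PP(\Omega_0)=1$ by \eqref{free}. On $\Omega_0$, in every ball, the functions $u_j$ with large $j$ are solutions and converge uniformly by \eqref{est}. Put $u:=\lim u_j$ on $\Omega_0$, and $u:=0$ elsewhere. Every step of the construction is Borel and commutes with translations, so $u$ is a solution over the given action.

If $j_0$ is large, then $\exp((b+2)2^J)+1\le\exp(e^J)$ for $J\ge j_0$. Hence on $\Omega_0$ estimate \eqref{est} implies
\begin{equation}\label{main}
|u(y)-u_J(y)|\le\tfrac12,\qquad\ell(|u(y)|)\le J\qquad\forall\,y\notin\bigcup_{j\ge J}G_j,\quad\forall\,J\ge j_0.
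\end{equation}
Together with Lemma~\ref{Lprob}, this gives \eqref{auxtail}. Next, if $2^{(k-1)/2}<R\le2^{k/2}$ and $k$ is large, then $g_u(R)\le j_k$ by \eqref{free} and \eqref{main}. By \eqref{blocks}, $\sum_{j\le j_k}\rho_j\le j_0+(2d+1)k$, which proves \eqref{auxgrowth}.

It remains to show that $u$ is nonconstant. The function $W:=\partial_1^{m+1}E$ does not vanish identically in $\R^d\setminus\{0\}$. Otherwise $\partial_1^{m+1}E=Q(\partial)\delta_0$ for a polynomial $Q$. Applying $L$, we would find that the symbol of $L$ divides $\xi_1^{m+1}$, contrary to \eqref{ell}.

Put $w:=\sum_{x\in X_0}W(\cdot-x)$. By \eqref{nets}, $|w(x+y)-W(y)|\le C$ for $x\in X_0$ and $0<|y|\le\frac12$. Moreover, $W(z)-W(2z)=(1-2^{-d-1})W(z)$ is unbounded near the origin. So there are a vector $z$ with $0<|z|<\frac18$, and a ball $D$ centred at $z$ of radius less than $|z|/2$, both depending only on $L$, such that
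\begin{equation}\label{osc}
|w(y)-w(y+z)|\ge3\quad\forall\,y\in X_0+D.
\end{equation}
The points $y$ and $y+z$ in \eqref{osc} lie at distance at least $|z|/2$ from $X_0$.

By \eqref{start}, for $|y-x|\ge2r_{j_0}$ the value $E*\mu_{j_0}^x(y)$ is an average of $W(y-x-se_1)$ over $0\le s\le r_{j_0}$. It therefore differs from $W(y-x)$ by at most $Cr_{j_0}|y-x|^{-d-2}$. Since $r_{j_0}=\rho_{j_0}\to0$, for large $j_0$ we have $|u_{j_0}-w|\le\frac12$ at all points whose distance from $X_0$ is at least $|z|/2$.

Let $G:=\bigcup_{j\ge j_0}G_j$. By \eqref{main} and \eqref{osc}, we have $|u(0)-u(z)|\ge1$ on the event
\[
\Omega_0\cap\{0\in X_0+D\}\cap\{0\notin G\}\cap\{z\notin G\}.
\]
The ball $B_{d+1}$ always contains a set $x+D$ with $x\in X_0$. By \eqref{fub} and Lemma~\ref{Lprob}, the probability of this event is at least
\[
|D|/|B_{d+1}|-2C_3\sum_{j\ge j_0}\rho_j^d,
\]
which is positive for large $j_0$. We now fix $j_0$.

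Neither $j_0$ nor the map $\omega\mapsto u_\omega$ depends on $\PP$. We have therefore shown that $u$ is nonconstant with positive probability under \emph{every} invariant probability measure on $\Omega$. If the invariant event $\{u\text{ is constant}\}$ had positive $\PP$-measure, conditioning on it would give an invariant measure without this property. Hence $u$ is almost surely nonconstant.
\end{proof}

\section{About the existence of solutions with a prescribed tail}

We deduce Theorem~\ref{Th1} from Theorem~\ref{Th3}. In this section constants may also depend on $T$. We may assume that $T(t)\to0$ as $t\to\infty$. Indeed, otherwise \eqref{reg} fails, and we can replace $T$ by $\min(T(t),(1+t)^{-1})$, which satisfies \eqref{tech} and \eqref{div}.

Put $\beta:=1-1/d$ and
\[
q_i:=T(2^{i+1})-T(2^{i+2}),\qquad s_i:=(2^{-i}q_i)^{1/d},\qquad i\ge0.
\]
We would like to take $\rho_j$ proportional to $s_i$ for $2^i\le j<2^{i+1}$. These numbers may drop too abruptly for \eqref{rho}, so we regularize them:
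\begin{equation}\label{choice}
\sigma_j:=\max(s_i,e^{-j/d})\ \text{ for }2^i\le j<2^{i+1},\qquad\rho_j:=\varepsilon\inf_{l\ge j}9^{l-j}\sigma_l,
\end{equation}
where $\varepsilon:=(6C_*)^{-1/d}$. Then $\varepsilon e^{-j/d}\le\rho_j\le\varepsilon\sigma_j\le1$ and $\rho_j\le9\rho_{j+1}$.

\begin{lemma}\label{Lrho}
The sequence \eqref{choice} satisfies $\sum\rho_j=\infty$ and
\begin{equation}\label{rtail}
C_*\sum_{j\ge\lfloor t\rfloor}\rho_j^d\le T(t)\quad\text{for all large }t.
\end{equation}
Under condition \eqref{reg} it also satisfies
\begin{equation}\label{rS}
S_T(t)\le C+C\sum_{j\le t}\rho_j\quad\forall\,t\ge0.
\end{equation}
\end{lemma}

\begin{proof}
If $2^i\le t<2^{i+1}$ and $t$ is large, then by \eqref{tech}
\[
\sum_{j\ge\lfloor t\rfloor}\sigma_j^d\le\sum_{l\ge i}q_l+\sum_{j\ge\lfloor t\rfloor}e^{-j}\le T(2^{i+1})+5e^{-t}\le6T(t).
\]
This is \eqref{rtail}.

Now let $i\ge1$ and $2^i\le j<\frac32\,2^i$. For $j\le l<2^{i+1}$ we have $\sigma_l\ge s_i$. For $l\ge2^{i+1}$ we have $l-j\ge l/4$, so $9^{l-j}\sigma_l\ge9^{l/4}e^{-l/2}\ge1\ge s_i$. Thus $\rho_j\ge\varepsilon s_i$ on the first half of each dyadic block, and
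\begin{equation}\label{rblock}
\sum_{2^i\le j<2^{i+1}}\rho_j\ge\frac\varepsilon2\,2^{i\beta}q_i^{1/d}.
\end{equation}
On the other hand, monotonicity of $T$ gives
\begin{equation}\label{Sblock}
S_T(2^{i+2})-S_T(2^{i+1})\le2^{(i+1)\beta}T(2^{i+1})^{1/d}.
\end{equation}
Since $T(2^{i+1})=\sum_{l\ge i}q_l$, we have
\[
\sum_i2^{i\beta}T(2^{i+1})^{1/d}\le\sum_i2^{i\beta}\sum_{l\ge i}q_l^{1/d}\le C\sum_l2^{l\beta}q_l^{1/d}.
\]
The left side is infinite by \eqref{div} and \eqref{Sblock}. Hence $\sum\rho_j=\infty$ by \eqref{rblock}.

Under \eqref{reg} we have $q_i\ge cT(2^{i+1})$ for large $i$. Then the left side of \eqref{Sblock} is at most a constant times the left side of \eqref{rblock}. Summing over the indices $i$ with $2^{i+1}\le t$, we get \eqref{rS}.
\end{proof}

So \eqref{rho} holds, and Theorem~\ref{Th3} provides a solution $u$. By \eqref{auxtail} and \eqref{rtail}, there is $t_1$ such that $T_u(t)\le T_u(\lfloor t\rfloor)\le T(t)$ for $t\ge t_1$. Under \eqref{reg}, estimates \eqref{auxgrowth} and \eqref{rS} give \eqref{upper}. Both properties persist if $u$ is replaced by $\lambda u$ with $0<\lambda\le1$. For small $\lambda$ and $0\le t\le t_1$,
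\[
T_{\lambda u}(t)\le\PP\{|u(0)|>e/\lambda\}\le T(t_1)\le T(t).
\]
This completes the proof of Theorem~\ref{Th1}.

\begin{proof}[Proof of sufficiency in Corollary~\ref{Cor}]
Assume \eqref{mom}. Put $w_i:=2^i\Phi(2^{i+1})^{-1/(d-1)}$ and $v_i:=w_0+\dots+w_i$. Then $v_i\to\infty$, and the Abel--Dini theorem gives $\sum w_i/v_i=\infty$ and $\sum w_i/v_i^d<\infty$. Consider on $(0,\infty)$ the measure
\[
\nu:=e^{-t}dt+\sum_{i\ge0}2^{-i(d-1)}(w_i/v_i)^d\,\delta_{2^{i+1}},
\]
and put $T(t):=\min\{1,\nu((t,\infty))\}$. This function satisfies \eqref{tech}. It also satisfies \eqref{div}, because $S_T(2^{i+1})-S_T(2^i)\ge w_i/(2v_i)$. For the solution $u$ from Theorem~\ref{Th1},
\[
\EE\,\Phi(\ell(|u(0)|))\le\Phi(0)+\int\Phi\,d\nu=\Phi(0)+\int_0^\infty\Phi(t)e^{-t}dt+\sum_i\frac{w_i}{v_i^d}<\infty.\qedhere
\]
\end{proof}

\section{Necessity of the integral condition}

We turn to Theorem~\ref{Th2}. As in the proof of \cite[Theorem~3A]{BGLS}, which goes back to Carleman \cite{Ca} and Domar \cite{Do1}, we follow the radii at which the maximum of $|u|$ reaches successive levels. In general $\log|u|$ is not subharmonic. We use propagation of smallness instead, as A.~Logunov and H.~Papazov \cite{LP} did for Levinson's theorem.

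We need the Remez inequality of Brudnyi and Ganzburg \cite{BG}: if $Q$ is a polynomial in $\R^d$, $B$ is a ball, and $Z\subset B$ has positive measure, then
\begin{equation}\label{remez}
\max_B|Q|\le\big(4d\,|B|/|Z|\big)^{\deg Q}\sup_Z|Q|.
\end{equation}
The case of complex coefficients follows by considering $\mathrm{Re}(e^{i\theta}Q)$.

\begin{lemma}\label{Lsmall}
Let $u\in\mathcal H$, $j\ge2$, $\ell(|u(x)|)\ge j$, and $\ell(|u|)\le j+1$ in $B(x,r)$. Then
\[
\big|\{y\in B(x,r):\ell(|u(y)|)>j-1\}\big|\ge cr^d.
\]
\end{lemma}

\begin{proof}
We may take $x=0$ and $r=1$. With $h:=e^j$ we have $|u(0)|\ge e^h$, and $|u|\le e^{3h}$ in $B_1$. Put
\[
\eta:=\frac1{4\log(8d)},\qquad n:=\lceil\eta h\rceil,\qquad\kappa:=\frac{e^{-3/\eta}}{2dC_0}\le\frac12.
\]
Let $Q$ be the Taylor polynomial of $u$ of degree $n-1$ at the origin. By \eqref{cauchy}, applied in balls of radius $\frac12$,
\[
|u-Q|\le e^{3h}(2dC_0\kappa)^n\le1\quad\text{in }B_\kappa.
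\]
Suppose that $\ell(|u|)\le j-1$, and hence $|u|\le e^{h/2}$, on at least half of $B_\kappa$. Then \eqref{remez} gives
\[
e^h\le|Q(0)|\le(8d)^{n-1}(e^{h/2}+1)\le2e^{3h/4}.
\]
This is false for $h\ge e^2$. So the lemma holds with $c=|B_\kappa|/2$.
\end{proof}

For a stationary random set $A$ put $M(A):=\sup_{R>0}|A\cap B_R|/|B_R|$. Wiener's maximal ergodic inequality \cite{Wi} states that
\begin{equation}\label{wiener}
\PP\{M(A)>\lambda\}\le C\lambda^{-1}\PP\{0\in A\}\quad\forall\,\lambda>0.
\end{equation}
Since $d>1$, it follows that
\begin{equation}\label{kolm}
\EE\,M(A)^{1/d}\le\int_0^\infty\min\big(1,Cs^{-d}\PP\{0\in A\}\big)ds\le C\,\PP\{0\in A\}^{1/d}.
\end{equation}
Let $u$ be as in Theorem~\ref{Th2}. For integers $j,J\ge2$ define
\[
A_j:=\{y:j-1<\ell(|u(y)|)\le j+1\},\quad p_j:=\PP\{0\in A_j\},\quad Y_J:=\sum_{j=2}^JM(A_j)^{1/d}.
\]

\begin{lemma}\label{Lmean}
Almost surely $M(A_j)\to0$ as $j\to\infty$. Moreover,
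\begin{equation}\label{mean}
\EE\,Y_J\le C\sum_{j=2}^Jp_j^{1/d}\le CS_T(J).
\end{equation}
\end{lemma}

\begin{proof}
The random variables $M(\{\ell(|u|)>j-1\})$ majorize $M(A_j)$ and are nonincreasing in $j$. They tend to zero in probability by \eqref{wiener}, and hence almost surely.

The first inequality in \eqref{mean} follows from \eqref{kolm}. Each point belongs to at most two sets $A_j$, so $\sum_{j\ge2^i}p_j\le2T(2^i-1)\le2T(2^{i-1})$ for $i\ge1$. By H\"older's inequality,
\[
\sum_{2^i\le j<2^{i+1}}p_j^{1/d}\le2^{i(1-1/d)}\big(2T(2^{i-1})\big)^{1/d}\le C\big(S_T(2^{i-1})-S_T(2^{i-2})\big).
\]
Summing over the indices $i$ with $2^i\le J$ gives the second inequality.
\end{proof}

Fix a nonconstant realization of $u$ for which $M(A_j)\to0$. The function $g_u$ is continuous, nondecreasing and unbounded. For each large integer $j$ let $R_j$ be the least radius with $g_u(R_j)=j$. These radii increase strictly to infinity.

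Choose $x_j\in B_{R_j}$ with $\ell(|u(x_j)|)=j$. The ball $B(x_j,R_{j+1}-R_j)$ lies in $B_{R_{j+1}}$, where $\ell(|u|)\le j+1$. By Lemma~\ref{Lsmall}, $|A_j\cap B_{R_{j+1}}|\ge c(R_{j+1}-R_j)^d$. Consequently
\[
1-\frac{R_j}{R_{j+1}}\le CM(A_j)^{1/d}.
\]
For large $j$ the right side is at most $\frac12$, and then $\log(R_{j+1}/R_j)\le2CM(A_j)^{1/d}$. Summing, we find a finite number $K$, depending on the realization, such that
\begin{equation}\label{logR}
\log R_J\le K+CY_J\quad\text{for all large }J.
\end{equation}
Thus $Y_J\to\infty$ with positive probability. By \eqref{mean},
\begin{equation}\label{pdiv}
\sum_jp_j^{1/d}=\infty
\end{equation}
and $S_T(J)\to\infty$, which is \eqref{div}.

Finally, \eqref{mean} and Fatou's lemma show that $\liminf_{J\to\infty}Y_J/S_T(J)<\infty$ almost surely. By \eqref{logR}, $\liminf_{J\to\infty}\log R_J/S_T(J)<\infty$ almost surely on the event that $u$ is nonconstant. Since $g_u(R_J)=J$, this gives \eqref{lower} and completes the proof of Theorem~\ref{Th2}.

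\begin{proof}[Proof of necessity in Corollary~\ref{Cor}]
Let $u$ be nontrivial and $\EE\,\Phi(\ell(|u(0)|))<\infty$. Then $\sum_{j\ge2}p_j\Phi(j-1)\le2\EE\,\Phi(\ell(|u(0)|))<\infty$. By H\"older's inequality,
\[
\sum_{j\ge2}p_j^{1/d}\le\Big(\sum_{j\ge2}p_j\Phi(j-1)\Big)^{1/d}\Big(\sum_{j\ge1}\Phi(j)^{-\frac1{d-1}}\Big)^{1-1/d}.
\]
The left side is infinite by \eqref{pdiv}. Hence the last series diverges, and \eqref{mom} follows.
\end{proof}

\end{document}
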